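# Sharp and two-term Weyl laws on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weyl's law with the sharp remainder on every bounded Lipschitz domain, in every dimension, for Dirichlet and for Neumann conditions. This removes the logarithm from Courant's estimate of 1920. We also prove Weyl's two-term formula on every Lipschitz domain whose periodic billiard trajectories have measure zero. Both results hold for semiclassical Bochner–Schrödinger operators. As consequences, the Dirichlet remainder on convex domains is bounded by a dimensional constant times the surface term, and Weyl's conjecture holds for a generic convex body.

## 1. Introduction

Kordyukov [Ko], extending Helffer and Robert [HR], expands $\operatorname{tr}f(P)$ for a semiclassical Bochner–Schrödinger operator $P$, with $f$ smooth and no boundary present. Such trace formulas are the first step towards counting eigenvalues, where $f$ is a sharp cutoff. The main difficulty in counting comes from the boundary.

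For the Laplacian on a bounded domain $\Omega\subset\mathbb R^d$, $d\ge2$, the two central statements about the counting function are the sharp Weyl law and Weyl's conjecture:

$$N(\lambda)=c_d|\Omega|\lambda^{d/2}+O(\lambda^{(d-1)/2}),\tag{1}$$

$$N(\lambda)=c_d|\Omega|\lambda^{d/2}+\tfrac{\kappa}{4}c_{d-1}|\partial\Omega|\lambda^{(d-1)/2}+o(\lambda^{(d-1)/2}).\tag{2}$$

Here $c_d$ is $(2\pi)^{-d}$ times the volume of the unit ball. Throughout, $\kappa=-1$ for Dirichlet and $\kappa=+1$ for Neumann conditions.

### Previous results

- For smooth boundaries, Seeley [Se] proved (1). Ivrii [Iv] proved (2) when the periodic billiard trajectories have measure zero. See also [DG, Me], and [SV] for references on piecewise smooth boundaries.
- Bronstein and Ivrii [BI] treat $C^1$ boundaries whose normal has a logarithmic or Dini-type modulus of continuity.
- For general Lipschitz domains, the best remainder I know of is Courant's $O(\lambda^{(d-1)/2}\log\lambda)$ [Co]. The logarithm persists in the quantitative bounds of Netrusov–Safarov [NS] and Jiang–Lin [JL], including the bound of [JL] for convex domains.
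- On Lipschitz domains the second term was known after averaging: for the heat trace by Brown [Br], and for Riesz means of every positive order by Frank and Larson [FL].
- For the planar Dirichlet problem, recent preprints announce Pólya's inequality on simply connected domains [TW] and an exact counting identity on rectifiable Jordan domains [EW]. I have not determined whether the latter implies that special case of (1).

### Setting and new results

Let $(X,g)$ be a closed Riemannian manifold of dimension $d\ge2$. Let $L$ be a Hermitian line bundle with Hermitian connection, and let $V\in C^\infty(X,\mathbb R)$. For $1/h\in\mathbb N$ put

$$\nabla^h=h\nabla^{L^{1/h}},\qquad P_X=(\nabla^h)^*\nabla^h+V.$$

This is the operator of [Ko] with trivial auxiliary bundle. If $L$ is trivial, every $h\in(0,1]$ is allowed.

Let $\Omega\subset X$ be a Lipschitz domain, so that locally $\Omega$ is the region above a Lipschitz graph. Let $P$ be the Dirichlet or Neumann realization in $\Omega$, defined by its quadratic form. Fix $E>\max V$, and let $N_h(E)$ be the number of eigenvalues of $P$ that are at most $E$.

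Only the data near $\overline\Omega$ matter. The setting therefore includes relatively compact Lipschitz domains in any manifold, with $E>\max_{\overline\Omega}V$.

**Theorem A.** *For every Lipschitz domain, locally uniformly in $E$,*

$$N_h(E)=c_dh^{-d}\int_\Omega(E-V)^{d/2}+O(h^{1-d}).$$

The magnetic billiard flow at energy $E$ is defined almost everywhere on any Lipschitz domain (§2.3).

**Theorem B.** *If the periodic points of this flow have Liouville measure zero, then*

$$N_h(E)=c_dh^{-d}\int_\Omega(E-V)^{d/2}+\frac\kappa4c_{d-1}h^{1-d}\int_{\partial\Omega}(E-V)^{(d-1)/2}dS+o(h^{1-d}).$$

In particular, (1) holds on every bounded Lipschitz domain in $\mathbb R^d$, and (2) holds there under Ivrii's dynamical hypothesis alone.

**Corollary C.**

1. *For every bounded open convex $\Omega\subset\mathbb R^d$ and every $\lambda>0$, the Dirichlet counting function satisfies*
$$\big|N(\lambda)-c_d|\Omega|\lambda^{d/2}\big|\le C(d)\,|\partial\Omega|\,\lambda^{(d-1)/2}.$$
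2. *Formula (2) holds, for both boundary conditions, on a dense $G_\delta$ set of convex bodies in the Hausdorff metric.*

The order of the remainder in Theorem A is optimal, by Theorem B. For Neumann conditions, "Lipschitz" cannot be replaced by "Hölder" [NS]. We do not address whether the dynamical hypothesis holds for all Euclidean domains.

### Method

Seeley observed that a wave packet need only be followed in one time direction. We use this to bound the contribution of each point of phase space to the remainder by the reciprocal length of a *chord* near it. Courant's method gives the reciprocal distance to the boundary instead. The first quantity is integrable by Santaló's formula, while the second diverges logarithmically.

For Theorem B we prove an Egorov theorem in spectral windows of width $h$ (Proposition 8). The reflection law comes from blowing up at almost every boundary point, so no analysis of glancing rays is needed. Our flux identity is modelled on that of Gérard and Leichtnam [GL] for $C^{1,1}$ boundaries.

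## 2. Preliminaries

Write

$$Q=(P-E)/h,\qquad \Pi=1_{(-\infty,0]}(Q),\qquad W=c_d(E-V)^{d/2},\qquad \delta(x)=\operatorname{dist}(x,X\setminus\Omega),$$

and define $Q_X,\Pi_X$ in the same way from $P_X$. Sections over $\Omega$ are extended by zero. The outward unit normal is $n$. Inner products are linear in the first variable, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

In a chart with a unitary frame, $\nabla^h=h\,d-i\mathbf A$, and the principal symbol is $p=|\xi-\mathbf A|_g^2+V$. The local phase spaces glue to $T^*X$ through the kinetic momentum $\xi-\mathbf A$. The following objects are then globally defined:

- the Hamilton field $H_p$ and its flow $\Psi_t$;
- the energy surface $\Sigma=\{p=E\}$ and its Liouville measure $\mu=dx\,d\xi/dp$;
- modulo $O(h)$, the quantization $\operatorname{Op}(b)$ of $b\in C_c^\infty(T^*X)$.

We use the standard calculus and Egorov's theorem on $X$ [DS, Zw].

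A *graph chart* is a coordinate box $\mathcal O=\mathcal O'\times I$ in which $\Omega=\{x_d>\varphi(x')\}$. There we write $\bar y=(y,\varphi(y))$ and $dS=J(y)\,dy$. Call $y$ *regular* if $\varphi$ is differentiable at $y$ and $y$ is a Lebesgue point of $\nabla\varphi$. Almost every $y$ is regular. At such a point, $\mathbb H_y$ denotes the tangent half-space and $P_y=p(\bar y,-i\partial)$ the frozen operator.

### 2.1 Three standard facts

**(S1)** *One has $1_{(-\infty,\lambda]}(P)(x,x)\le Ch^{-d}\langle\lambda\rangle^{d/2}$ for $x\in\Omega$.*

This follows from the diamagnetic inequality and the heat kernel bound $Ct^{-d/2}$, $t\le1$, on Lipschitz domains. For the Euclidean Dirichlet Laplacian, $C$ depends only on $d$.

A *smoothed step* is a function $F=1_{(-\infty,0]}*\rho$, where $\hat\rho\in C_c^\infty(\mathbb R)$ is real, even and equal to $1$ near $0$.

**(S2)** *If $\operatorname{supp}\hat\rho$ is small enough, then, uniformly in $x\in X$ and locally uniformly in $E$,*

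$$F(Q_X)(x,x)=h^{-d}W(x)+O(h^{2-d}),\qquad \Pi_X(x,x)=h^{-d}W(x)+O(h^{1-d}).$$

This is the local Weyl law without boundary, obtained by Hörmander's method [Hö, DS]. We recall why there is no term of order $h^{1-d}$ in the first formula. The smooth trace formula [HR, Ko] has zero second coefficient, because the subprincipal symbol vanishes. For $f\in C_c^\infty((\max V,\infty))$, stationary phase in the short-time parametrix expands $h^{-1}[f(P_X)\rho((P_X-\lambda)/h)](x,x)$ in powers of $h$. Testing in $\lambda$ identifies the coefficients with those of the smooth trace formula. One then integrates over $\lambda\le E$.

**(S3)** *If $u\in\operatorname{Dom}P$, then $\nabla u$ has boundary values in $L^2(\partial\Omega)$, and the Green and Rellich integrations by parts are valid.*

Locally, $u$ is the sum of an $H^2$ function and a solution of a homogeneous equation with Dirichlet data in $H^1(\partial\Omega)$ or Neumann data in $L^2(\partial\Omega)$. The gradient of such a solution has nontangential limits and a square-integrable nontangential maximal function. This is due to Jerison and Kenig [JK], and on manifolds to Mitrea and Taylor [MT].

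### 2.2 Rellich and Morawetz estimates

For $u\in\operatorname{Dom}P$ put

$$e=|u|^2+|\nabla^hu|^2,\qquad \|u\|_\partial^2=\int_{\partial\Omega}e\,dS,\qquad \mathcal N(u)=(\|u\|+\|Qu\|)(\|u\|+h\|Qu\|).$$

The next lemma uses classical multipliers; compare [PV].

**Lemma 1.**

(a) *In the Dirichlet case, $\|u\|_\partial^2\le C\mathcal N(u)$. In the Neumann case, $\|u\|_\partial^2\le C\mathcal N(u)+C\|u\|^2_{L^2(\partial\Omega)}$.*

(b) *For $x_0\in X$ and $h\le r\le1$,*

$$r^{-1}\int_\Omega\langle\operatorname{dist}(x,x_0)/r\rangle^{-3}|u|^2\le C\big(\mathcal N(u)+\|u\|_\partial^2\big).$$

*The same holds for $P_X$, without the boundary term.*

*Proof.* The quadratic form gives $\int(e+|Qu|e^{1/2})\le C\mathcal N(u)$. Put

$$l=|\nabla^hu|^2-(E-V)|u|^2,\qquad \mathcal T=2\operatorname{Re}(\nabla^hu\otimes\overline{\nabla^hu})-l\,g.$$

The curvature of $L^{1/h}$ is $O(1/h)$, so the equation gives $|\operatorname{div}\mathcal T|\le C(e+|Qu|e^{1/2})$. Hence, for a smooth vector field $Y$,

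$$\int_{\partial\Omega}\mathcal T(n,Y)=\int_\Omega\mathcal T\cdot\nabla Y+O(\|Y\|_\infty\mathcal N(u)).\tag{3}$$

The boundary integrand is $(Y\cdot n)|\nabla^hu|^2$ in the Dirichlet case and $-(Y\cdot n)l$ in the Neumann case. Choosing $Y$ with $Y\cdot n\ge c>0$ proves (a).

For (b), embed $X$ isometrically in a Euclidean space and put $\varrho=(|x-x_0|^2+r^2)^{1/2}$. Then $|\nabla\varrho|\le1$ and $\operatorname{Hess}\varrho\ge(r^2\varrho^{-3}-C)g$. Set

$$\mathcal M=\mathcal N(u)+\|u\|_\partial^2+h^2\int\varrho^{-3}|u|^2.$$

We have $l=\frac{h^2}2\Delta|u|^2+h\operatorname{Re}(Qu\,\bar u)$, where $\Delta=\operatorname{div}\operatorname{grad}$. Integration by parts therefore gives $|\int a\,l|\le C\mathcal M$ whenever $|\nabla^ja|\le C\varrho^{-1-j}$ for $j\le2$.

Use this with $a=\Delta\varrho$, and use (3) with $Y=\nabla\varrho$. The result is $r^2\int\varrho^{-3}|\nabla^hu|^2\le C\mathcal M$. Using it again with $a=r^2\varrho^{-3}$ gives $r^2\int\varrho^{-3}|u|^2\le C\mathcal M$.

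If $r\ge C_0h$ with $C_0$ large, the last term of $\mathcal M$ is absorbed on the left. The range $h\le r\le C_0h$ follows from the case $r=C_0h$. ∎

### 2.3 The billiard flow

Let $\Sigma_\Omega$ and $\Sigma_\partial$ be the parts of $\Sigma$ over $\Omega$ and $\partial\Omega$. The set $\Sigma_\partial$ is a Lipschitz hypersurface. Let $\mu_\partial$ be the absolute flux of $\mu$ through it, which is a finite measure.

In a flow box with coordinates $(\mathsf y,t)$ and $\mu=d\mathsf y\,dt$, the area formula says

$$\int\beta\,d\mu_\partial=\int\sum_{t:\,(\mathsf y,t)\in\Sigma_\partial}\beta(\mathsf y,t)\,d\mathsf y.\tag{4}$$

So almost every trajectory of $\Psi_t$ meets the boundary at a discrete set of times. Each time it crosses transversally, at a point where the tangent plane exists.

By Poincaré recurrence, almost every entry into $\Omega$ is followed by an exit, and almost every exit is preceded by an entry. By (4), the map from entry to exit preserves $\mu_\partial$. So does reflection of the kinetic momentum in the tangent plane. Their composition is the billiard map. By recurrence again, the flight times along almost every orbit of this map have infinite sum.

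We obtain an almost everywhere defined, $\mu$-preserving flow $\Phi_t$ on $\Sigma_\Omega$, which agrees with $\Psi_t$ between reflections. Let $\mathcal L$ be the generator of the group $f\mapsto f\circ\Phi_t$ on $L^1(\Sigma_\Omega)$.

**Lemma 2.** *Let $f,f'\in L^1(\Sigma_\Omega)$, extended by zero. Suppose that $H_pf=f'+\beta\mu_\partial$ as distributions on $\Sigma$, where $\beta\in L^1(\mu_\partial)$ is odd under reflection. Then $f\in\operatorname{Dom}\mathcal L$ and $\mathcal Lf=f'$.*

*Proof.* By (4) and Fubini's theorem, along almost every trajectory of $\Psi_t$ the function $f$ has derivative $f'$ between crossings and jumps by $\beta$ at crossings. Since $f=0$ outside $\Omega$, its limit from inside is $\beta$ at an entry and $-\beta$ at an exit. By oddness these limits match under reflection.

Thus, for almost every $z$, the function $t\mapsto f(\Phi_tz)$ is absolutely continuous with derivative $f'(\Phi_tz)$. ∎

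## 3. The sharp remainder

### 3.1 An integrable escape time

Fix small constants $c_0\in(0,\frac12]$ and $T_0\in(0,1]$. For $z\in\Sigma_\Omega$ over a point $x$, define $\tau(z)$ as follows. It is the largest $T\le T_0$ such that, *in at least one time direction*, the trajectory of $z$ stays in $\{\delta\ge c_0\delta(x)\}$ for time $T$. Clearly $\tau(z)\ge c\,\delta(x)$.

**Lemma 3.** *If $c_0$ and $T_0$ are small enough, then $\int_{\Sigma_\Omega}\tau^{-1}d\mu<\infty$.*

*Proof.* Let $\ell(z)\in(0,\infty]$ be the length of the maximal time interval around $0$ during which $\Psi_tz$ stays over $\Omega$. The integral of $1/\ell$ along each finite chord is $1$. So (4) gives Santaló's bound

$$\int_{\Sigma_\Omega}\ell^{-1}d\mu\le\mu_\partial(\Sigma_\partial).\tag{5}$$

It suffices to work close to the boundary, in a compact part of a graph chart. There $\operatorname{ht}(x)=x_d-\varphi(x')$ is comparable to $\delta(x)$. Parametrize $\Sigma$ smoothly by $(x,v)$ with $v\in S^{d-1}$, so that $\mu$ is comparable to $dx\,dv$. Let $x_t(x,v)$ be the position at time $t$.

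Put $x^\flat=x-\frac12\operatorname{ht}(x)e_d\in\Omega$. Since $\partial_xx_t=I+O(t)$,

$$x_t(x,v)=x_t(x^\flat,v)+\tfrac12\operatorname{ht}(x)\,(e_d+O(t)).$$

As $\varphi$ is Lipschitz, for $T_0$ small and $|t|\le T_0$ this implies

$$\operatorname{ht}(x_t(x,v))\ge\operatorname{ht}(x_t(x^\flat,v))+\tfrac14\operatorname{ht}(x).$$

So the trajectory from $x$ keeps a distance $c_0\delta(x)$ from the boundary for as long as the trajectory from $x^\flat$ stays in $\Omega$. Hence

$$\tau(x,v)\ge\min\big(T_0,\tfrac12\ell(x^\flat,v)\big).$$

The map $x\mapsto x^\flat$ is bi-Lipschitz with Jacobian $\frac12$. The lemma now follows from (5). ∎

### 3.2 One dyadic layer

Choose smooth real functions $\theta_s$, $s\in2^{\mathbb Z}$, such that

$$\sum_s\theta_s^2=1\text{ on }\Omega,\qquad \operatorname{supp}\theta_s\subset\{s/2\le\delta\le2s\},\qquad|\partial^\alpha\theta_s|\le C_\alpha s^{-|\alpha|}.$$

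Only $s\le2\operatorname{diam}X$ occur. Put $\Omega_s=\{s/4\le\delta\le4s\}$.

**Proposition 4.**

(a) *If $\Lambda:=s/h\ge\Lambda_0$, then*

$$\big|\operatorname{tr}\theta_s(\Pi-\Pi_X)\theta_s\big|\le Ch^{1-d}\Big(\Lambda^{-1/8}\frac{|\Omega_s|}s+\int_{\Sigma|_{\Omega_s}}\frac{d\mu}\tau\Big).$$

*Given $c_0$ and $T_0$, the constants $C$ and $\Lambda_0$ do not depend on $\Omega$.*

(b) *Fix $s$. If $F$ is a smoothed step and $\operatorname{supp}\hat\rho$ is small enough, then $\operatorname{tr}\theta_s(F(Q)-F(Q_X))\theta_s=O(h^\infty)$.*

*Proof.* Using a fixed quadratic partition of unity, assume that $\theta_s$ is supported in a compact part of a chart. Identify $L^2$ there with $L^2(dx)$. Put

$$w=\sqrt{hs},\qquad\sigma=h/w=\Lambda^{-1/2}.$$

A *packet at* $z=(x_0,\xi)$, with $x_0\in\Omega_s$, is a function

$$\psi(x)=w^{-d/2}a((x-x_0)/w)\,e^{i\xi\cdot x/h},$$

where $a$ ranges over a bounded subset of $C_c^\infty(B(0,1))$. Since $w=s\sigma\le C\sigma$,

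$$(P-p(z))\psi=\sigma\langle\xi\rangle^2\psi'\tag{6}$$

for another packet $\psi'$ at $z$.

Fix one $a$ with $\|a\|_{L^2}=1$, and multiply the resulting functions by $\theta_s$. This gives packets $\psi_z$, which vanish unless $x_0\in\Omega_s$. By Plancherel's theorem,

$$\operatorname{tr}\theta_s(\Pi-\Pi_X)\theta_s=(2\pi h)^{-d}\int\langle(\Pi-\Pi_X)\psi_z,\psi_z\rangle\,dz,\tag{7}$$

and similarly for $F$.

*Step 1: large momenta.* Let $|\xi|\ge C_1$, with $C_1$ large. Let $F$ be the sharp step or a smoothed step. Iterating (6) gives $\|1_{(-\infty,E+1]}(P)\psi\|\le C_N\sigma^N$. Since $h\le C\sigma$, also $\|F(Q)\psi\|\le C_N\sigma^N$.

The operators $P^NF(Q)$ are uniformly bounded. Interior elliptic regularity and integration by parts therefore give $\|F(Q)\psi\|\le C_N\langle\xi\rangle^{-N}$ as well. Both bounds also hold for $Q_X$. Taking their geometric mean, we see that $\{|\xi|\ge C_1\}$ contributes $O(h^{-d}|\Omega_s|\Lambda^{-\infty})$ to (7).

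From now on $|\xi|\le C_1$.

*Step 2: propagation.* Call $T$ *admissible* for $z$ if

$$cs\le T\le\min(T_0,s\Lambda^{1/4})$$

and the trajectory of $z$ stays in $\{\delta\ge c_0s/8\}$ for time $T$ in at least one direction. For a small fixed $c$, the value $T=cs$ is always admissible. We claim that, for admissible $T$,

$$\big|\langle(e^{-itQ}-e^{-itQ_X})\psi,\psi\rangle\big|\le C_N\frac{|t|}h\Lambda^{-N},\qquad|t|\le T.\tag{8}$$

Replacing $t$ by $-t$ conjugates the inner product. So we need only consider the good time direction.

Let $r=s\Lambda^{-1/8}$. Let $\chi$ be a cutoff at scale $r$ around $x_0$, equal to $1$ on $\operatorname{supp}\psi$. Apply Fourier inversion to $a$. This writes $\psi=\chi\psi$ as a superposition of the functions

$$\chi e^{i\eta\cdot x/h},\qquad|\eta-\xi|\le\sigma\Lambda^{1/8}=\Lambda^{-3/8},$$

with total weight $O(w^{-d/2})$, plus a tail $\psi''\in C_c^\infty(\Omega)$. The tail satisfies $\|(P-E)\psi''\|=O(\Lambda^{-\infty})$, so it contributes $O(|t|h^{-1}\Lambda^{-\infty})$.

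For each $\eta$, take the WKB solution $e^{iS/h}\sum_{j\le M}h^jb_j$ of $(-ih\partial_t+P_X)u=0$ with initial value $\chi e^{i\eta\cdot x/h}$. For $T_0$ small, the phase is smooth on $|t|\le T_0$, with uniform bounds. The transport equations give

$$|\partial_x^\alpha b_j|\le C_{j,\alpha}(T/r^2)^jr^{-|\alpha|}.$$

The error in the equation is therefore $O((hT/r^2)^M)=O(\Lambda^{-M/2})$, on a set of volume $O(r^d)$.

The amplitudes are supported within distance $C(r+T\Lambda^{-3/8})\le Cs\Lambda^{-1/8}$ of the trajectory of $z$. For $\Lambda_0$ large, they are thus compactly supported in $\Omega$. The same function is then an approximate solution for both $P$ and $P_X$. Duhamel's formula proves (8), since $(r/w)^{d/2}$ is a fixed power of $\Lambda$ and $M$ is arbitrary.

Suppose that $G$ is bounded, $G'\in\mathcal S(\mathbb R)$ and $\operatorname{supp}\widehat{G'}\subset[-1,1]$. Then

$$G(\omega)=G(0)+\frac1{2\pi}\int\widehat{G'}(t)\,\frac{e^{it\omega}-1}{it}\,dt,$$

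so (8) gives

$$\langle(G(TQ)-G(TQ_X))\psi,\psi\rangle=O(\Lambda^{-\infty}).\tag{9}$$

With $T=cs$ and Step 1, this proves (b).

*Step 3: a Tauberian bound for one packet.* Let $F_0$ be a smoothed step with $\operatorname{supp}\hat\rho\subset[-1,1]$. There is $F_1\in\mathcal S$ with $\operatorname{supp}\hat F_1\subset[-1,1]$ and $|F_0-1_{(-\infty,0]}|\le F_1$. To construct it, sum integer translates of a nonnegative band-limited Schwartz function with rapidly decreasing coefficients. Applying (9) to $F_0$ and $F_1$ gives

$$|\langle(\Pi-\Pi_X)\psi,\psi\rangle|\le C\|\langle TQ_X\rangle^{-2}\psi\|^2+O(\Lambda^{-\infty}).$$

If $u=\langle TQ_X\rangle^{-1}v$, then $\mathcal N(u)\le C\|v\|^2/T$. Lemma 1(b) on $X$ with radius $w$, and duality, give

$$\|\langle TQ_X\rangle^{-1}\psi\|^2\le Cw/T$$

for every packet. By (6), $(p(z)-E)\psi=hQ_X\psi-\sigma\langle\xi\rangle^2\psi'$. Since $h/T\le C\sigma$, it follows that

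$$|p(z)-E|\,\|\langle TQ_X\rangle^{-2}\psi\|\le C\sigma(w/T)^{1/2}.$$

Altogether,

$$|\langle(\Pi-\Pi_X)\psi,\psi\rangle|\le C\,\frac wT\Big\langle\frac{p(z)-E}\sigma\Big\rangle^{-2}+O(\Lambda^{-\infty}).\tag{10}$$

*Step 4: integration.* Where $|p(z)-E|>\Lambda^{-3/8}$, take $T=cs$. Since $w\sigma=h$, this region contributes at most $Ch^{1-d}\Lambda^{-1/8}|\Omega_s|/s$ to (7).

Where $|p(z)-E|\le\Lambda^{-3/8}$, rescale the kinetic momentum of $z$ to obtain a point $\hat z\in\Sigma$. Put $T=\min(\tau(\hat z),s\Lambda^{1/4})$. Up to time $T$, the positions along the trajectories of $z$ and $\hat z$ differ by at most $CT\Lambda^{-3/8}\le Cs\Lambda^{-1/8}$. So $T$ is admissible for $z$.

In this region $dz\le C\,dp\,d\mu(\hat z)$. Its contribution is therefore at most

$$Ch^{-d}w\sigma\int_{\Sigma|_{\Omega_s}}\Big(\frac1\tau+\frac1{s\Lambda^{1/4}}\Big)d\mu.$$

Finally, the errors $h^{-d}|\Omega_s|\Lambda^{-N}$ equal $h^{1-d}\Lambda^{1-N}|\Omega_s|/s$. This proves (a). ∎

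### 3.3 Proof of Theorem A

For a bounded function $\vartheta$ put

$$\mathcal R_h(\vartheta)=h^{d-1}\int_\Omega\vartheta(x)\big(\Pi(x,x)-h^{-d}W(x)\big).$$

We must bound $\mathcal R_h(1)$. We have $|\{0<\delta<s\}|\le Cs$, and each point lies in at most five of the sets $\Omega_s$. Proposition 4(a) and (S2) therefore give, for $M\ge\Lambda_0$ and $s_0>0$,

$$\sum_{Mh\le s<s_0}|\mathcal R_h(\theta_s^2)|\le C\Big(M^{-1/8}+s_0+\int_{\Sigma_\Omega\cap\{\delta<4s_0\}}\frac{d\mu}\tau\Big).\tag{11}$$

Take $M=\Lambda_0$ and $s_0=3\operatorname{diam}X$. The right side is finite by Lemma 3.

The remaining cutoff $\vartheta_M=\sum_{s<Mh}\theta_s^2$ is supported in $\{\delta\le2Mh\}$. So $|\mathcal R_h(\vartheta_M)|\le CM$ by (S1). All constants are locally uniform in $E$. ∎

## 4. The boundary term

**Lemma 5.** *For every Lipschitz domain,*

$$\lim_{M\to\infty}\limsup_{h\to0}\Big|\mathcal R_h(\vartheta_M)-\frac\kappa4c_{d-1}\int_{\partial\Omega}(E-V)^{(d-1)/2}dS\Big|=0.$$

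*Proof.* Fix a regular point $y$, a function $f\in C_c^\infty(\mathbb H_y)$ and $\lambda\in\mathbb C\setminus\mathbb R$. Put $f_h=h^{-d/2}f((\cdot-\bar y)/h)$.

Rescale $(P-\lambda)^{-1}f_h$ back to unit scale. Extend it across the graph, by zero in the Dirichlet case and by vertical reflection in the Neumann case. The resulting functions are bounded in $H^1$ on boxes that exhaust $\mathbb R^d$.

The indicator functions of the rescaled domains converge almost everywhere to that of $\mathbb H_y$. So every weak limit solves the weak Dirichlet or Neumann problem $(P_y-\lambda)U=f$ in $H^1(\mathbb H_y)$. By uniqueness,

$$\langle(P-\lambda)^{-1}f_h,f_h\rangle\to\langle(P_y-\lambda)^{-1}f,f\rangle,$$

where $P_y$ now carries the boundary condition on $\mathbb H_y$. Thus the spectral measures converge weakly. The limit has no atoms, so $\langle\Pi f_h,f_h\rangle$ also converges to its half-space counterpart.

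By interior regularity, the rescaled kernels of $\Pi$ are locally bounded with all derivatives. They therefore converge locally uniformly on $\mathbb H_y\times\mathbb H_y$.

The constant magnetic potential in $P_y$ can be gauged away. The method of images then gives, for $x\in\mathbb H_y$ at distance $t$ from $\partial\mathbb H_y$,

$$h^d\Pi(\bar y+hx,\bar y+hx)\to W(\bar y)+\kappa\Theta_y(t),\qquad\Theta_y(t)=(2\pi)^{-d}\int_{|\xi|^2<E-V(\bar y)}\cos(2t\xi_d)\,d\xi.$$

Uniformly in $y$, we have $\Theta_y(t)=O(\langle t\rangle^{-(d+1)/2})$, which is integrable. By Fourier inversion,

$$\int_0^\infty\Theta_y(t)\,dt=\tfrac14c_{d-1}(E-V(\bar y))^{(d-1)/2}.$$

In a graph chart, write points as $\bar y+hx$ with $x$ vertical, and use $(y,t)$ as coordinates. The volume element is $h(1+o(1))\,dS\,dt$ for bounded $t$. The function $\vartheta_M$ lies in $[0,1]$, equals $1$ for $t\le cM$, and vanishes for $t\ge CM$.

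By (S1), dominated convergence applies for fixed $M$. After summing over a partition of unity, the upper limit in the statement is at most $C\int_{cM}^\infty\langle t\rangle^{-(d+1)/2}dt$. ∎

## 5. Propagation through a Lipschitz boundary

Put $\operatorname{tr}_h=(2\pi h)^{d-1}\operatorname{tr}$. Let $\langle K,K'\rangle_2=\operatorname{tr}_h(KK'^*)$, with norm $\|\cdot\|_2$. Theorem A and (S1) give

$$\operatorname{tr}_h1_{[\omega,\omega+1]}(Q)\le\begin{cases}C,&|\omega|\le c/h,\\ C\langle\omega\rangle^d,&\omega\in\mathbb R.\end{cases}\tag{12}$$

In particular, for fixed $R$ the space $\mathcal E_R=\operatorname{Ran}1_{[-R,R]}(Q)$ has dimension $O(h^{1-d})$.

Fix any sequence $h\to0$. To avoid repeated extraction of subsequences, let $\operatorname{Lim}$ denote the limit along a free ultrafilter on this sequence.

Let $\gamma=(\gamma_h)$ be a family of self-adjoint operators with $\|\gamma\|_1:=\operatorname{Lim}\operatorname{tr}_h|\gamma|<\infty$. Its semiclassical measure is

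$$\nu_\gamma(b)=\operatorname{Lim}\operatorname{tr}_h(\operatorname{Op}(b)\gamma),\qquad b\in C_c^\infty(T^*X).$$

This is a real measure carried by the part of $T^*X$ over $\overline\Omega$. Its total variation is at most $\|\gamma\|_1$, and it is positive if $\gamma\ge0$.

Call a family of maps $K:\mathbb C^{n_h}\to\mathcal E_R$ *tame* if

$$n_h=O(h^{1-d}),\qquad\|Kv\|+\|Kv\|_\partial\le C|v|.$$

### 5.1 The flux identity

Work in a graph chart. Define the boundary datum

$$\mathsf Du=J\,\nabla_n^hu|_{\partial\Omega}\ \text{ (Dirichlet)},\qquad\mathsf Du=J\,u|_{\partial\Omega}\ \text{ (Neumann)},$$

as a function on $\mathcal O'$, extended by zero to $\mathbb R^{d-1}$. Let $\operatorname{Op}'$ be the left semiclassical quantization on $\mathbb R^{d-1}$. It satisfies $\|\operatorname{Op}'(q)\|_2=\|q\|_{L^2}$, so its symbols need not be continuous.

For regular $y$ and $\eta\in\mathbb R^{d-1}$, consider the line of covectors $\xi$ at $\bar y$ with $\xi'+\xi_d\nabla\varphi(y)=\eta$. Parametrize it by the inward normal component $\zeta$ of $\xi-\mathbf A$. On this line

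$$p-E=\zeta^2-k^2,$$

which defines a real number $k^2=k^2(y,\eta)$.

If $k^2>0$, take $k>0$. The line then meets $\Sigma$ at two points $z_\pm(y,\eta)$, with $\zeta=\mp k$, and reflection exchanges them. The maps $z_\pm$ carry $dy\,d\eta$ to $\mu_\partial$ on the outward and inward parts of $\Sigma_\partial$.

**Lemma 6.** *Let $K$ be tame and $\gamma=KK^*$. There is a nonnegative $m\in L^2\cap L^\infty(\mathcal O'\times\mathbb R^{d-1})$ such that*

$$\operatorname{Lim}\langle\operatorname{Op}'(q)\mathsf DK,\mathsf DK\rangle_2=\int qm\qquad\text{for all }q\in L^2(\mathcal O'\times\mathbb R^{d-1}).$$

*It vanishes almost everywhere on $\{k^2\le0\}$. For real $b\in C_c^\infty(T^*\mathcal O)$,*

$$\nu_\gamma(H_pb)+\nu_{i[Q,\gamma]}(b)=\int_{k^2>0}\frac{k^\kappa}{2J}\big(b(z_+)-b(z_-)\big)\,m\,dy\,d\eta.\tag{13}$$

*For $b$ supported away from the boundary, the left side is zero.*

*Proof.* The operator $(\mathsf DK)(\mathsf DK)^*$ is uniformly bounded and has rank $O(h^{1-d})$. The displayed limit is therefore a bounded functional of $q\in L^2$, which defines $m$. For $a\in C_c^\infty$, the calculus gives

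$$\int|a|^2m=\operatorname{Lim}\|\operatorname{Op}'(a)\mathsf DK\|_2^2\le C\|a\|_{L^2}^2.$$

Hence $0\le m\le C$.

*Step 1: Green's formula.* For $u\in\operatorname{Dom}P$ and smooth $v$,

$$\langle u,Q_Xv\rangle-\langle Qu,v\rangle=\int_{\partial\Omega}\big(\nabla^h_nu\,\bar v-u\,\overline{\nabla^h_nv}\big)dS.\tag{14}$$

Let $B$ be a self-adjoint quantization of $b$, with kernel compactly supported in the chart. Put

$$\mathsf Su=Bu|_{\partial\Omega}\ \text{ (Dirichlet)},\qquad\mathsf Su=-\nabla_n^hBu|_{\partial\Omega}\ \text{ (Neumann)}.$$

Take $v=Bu$ in (14), take twice the imaginary part, and sum over the columns $u$ of $K$. Since $i[Q_X,B]=\operatorname{Op}(H_pb)+O(h)$, we obtain

$$\nu_\gamma(H_pb)+\nu_{i[Q,\gamma]}(b)=2\operatorname{Lim}\operatorname{Im}\langle\mathsf DK,\mathsf SK\rangle_2.\tag{15}$$

Away from the boundary, the same computation gives zero.

*Step 2: blow-up.* Fix a regular $y$. Let $u_h=Kv_h$, with arbitrary unit vectors $v_h$, and put

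$$U_h(x)=h^{(d-1)/2}u_h(\bar y+hx),\qquad G_h(x')=h^{(d-1)/2}(\mathsf Du_h)(y+hx').$$

By tameness, $G_h$ is bounded in $L^2$. By Lemma 1(b) with $r=h$, $U_h$ is bounded in $L^2(\langle x\rangle^{-3}dx)$. Pass to a subsequence along which they converge weakly, to $J(y)G$ and $U$ respectively. Then $U$ is supported in $\overline{\mathbb H_y}$.

Use linear coordinates $(x',t)$, where $x'$ parametrizes the tangent plane as a graph and $t$ is the inward normal distance. Gauge away the constant normal component of $\mathbf A(\bar y)$.

Apply (14) to $h^{-(d-1)/2}v((\cdot-\bar y)/h)$, with $v\in C_c^\infty(\mathbb R^d)$. The term containing $Qu_h$ is $O(h^{1/2})$. The rescaled graphs converge locally uniformly, and their normals converge in $L^2_{\rm loc}$. So we may pass to the limit. After Fourier transformation in $x'$, the result is

$$(-\partial_t^2-k^2)\hat U=\begin{cases}\hat G(\eta)\,\delta_0(t)&\text{(Dirichlet)},\\-\hat G(\eta)\,\delta_0'(t)&\text{(Neumann)},\end{cases}\tag{16}$$

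where $\delta_0$ is the Dirac mass.

Test (16) against $a(\eta)e^{-|k|t}$, cut off for $t<-1$, where $a\in C_c^\infty(\{k^2<0\})$. This is a Schwartz function that solves the homogeneous equation near $\{t\ge0\}$. It follows that $\hat G=0$ on $\{k^2<0\}$.

Equation (16) is an ordinary differential equation in $t$, so it has only one solution supported in $\{t\ge0\}$. Thus

$$\hat U=\hat G(\eta)\,\mathsf s(t)\,1_{t>0},\qquad\mathsf s(t)=\begin{cases}-\sin(kt)/k&\text{(Dirichlet)},\\ \cos(kt)&\text{(Neumann)}.\end{cases}$$

*Step 3: the symbol of $\mathsf S$.* Write $b(\bar y,\cdot)$ as a function of $(\eta,\zeta)$. Put $\tilde b=b$ in the Dirichlet case and $\tilde b=i\zeta b$ in the Neumann case. Define

$$q(y,\eta)=\frac{1_{k^2>0}}{2\pi J(y)}\int_0^\infty\mathsf s(t)\int_{\mathbb R}e^{-it\zeta}\,\tilde b(\eta,\zeta)\,d\zeta\,dt.$$

The inner integral decays rapidly in $t$, and $|\mathsf s(t)|\le1+t$. So $q$ is bounded, measurable and compactly supported. Fourier sine or cosine inversion gives, on $\{k^2>0\}$,

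$$\operatorname{Im}q=\frac{k^\kappa}{4J}\big(b(z_-)-b(z_+)\big).\tag{17}$$

The number $h^{(d-1)/2}\mathsf Su_h(y)$ is the pairing of $U_h$ with the rescaled kernel of $\mathsf S$ at $y$. This kernel converges in $\mathcal S(\mathbb R^d)$. By Step 2, the pairing tends to

$$(2\pi)^{1-d}\int q(y,\eta)J(y)\hat G(\eta)\,d\eta.$$

By weak convergence of $G_h$, this is also the limit of $h^{(d-1)/2}(\operatorname{Op}'(q)\mathsf Du_h)(y)$.

The vectors $v_h$ were arbitrary, and the argument applies to every subsequence. Hence, for every regular $y$,

$$h^{d-1}\sup_{|v|=1}\big|\big((\mathsf S-\operatorname{Op}'(q)\mathsf D)Kv\big)(y)\big|^2\to0.$$

The bounds on $U_h$ and $G_h$ show that this quantity is bounded uniformly in $y$ and $h$. Its integral over $y$ is a constant times the squared $\|\cdot\|_2$ norm. By dominated convergence,

$$\|\mathsf SK-\operatorname{Op}'(q)\mathsf DK\|_2\to0.$$

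The right side of (15) therefore equals $-2\int m\operatorname{Im}q$. With (17), this is (13).

Finally, let $q_1$ be bounded, compactly supported, and zero outside $\{k^2<0\}$. Since $\hat G=0$ on that set, the same argument gives $\|\operatorname{Op}'(q_1)\mathsf DK\|_2\to0$. So $m=0$ on $\{k^2<0\}$. The set $\{k^2=0\}$ is null. ∎

### 5.2 Most of a spectral window is tame

**Lemma 7.** *For all $R,\varepsilon>0$ there is $C$ with the following property. For all small $h$, the bound $\|u\|_\partial\le C\|u\|$ holds on a subspace of $\mathcal E_R$ of codimension at most $\varepsilon h^{1-d}$.*

*Proof.* In the Dirichlet case, Lemma 1(a) gives the bound on all of $\mathcal E_R$.

In the Neumann case, by Lemma 1(a) it suffices to bound $\|u\|_{L^2(\partial\Omega)}$. Suppose this is impossible, and consider the singular values of the trace map $\mathcal E_R\to L^2(\partial\Omega)$. We obtain a sequence $h\to0$ and subspaces $Z_h\subset\mathcal E_R$ such that

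$$\dim Z_h\ge\varepsilon h^{1-d},\qquad\|u\|\le o(1)\,\|u\|_{L^2(\partial\Omega)}\quad\text{on }Z_h.$$

Let the columns of $K$ be a basis of $Z_h$ that is orthonormal in $L^2(\partial\Omega)$. By Lemma 1(a), $K$ is tame. Also $\|K\|\to0$, so the left side of (13) vanishes for every $b$. The maps $z_\pm$ are injective and have disjoint images. Hence $m=0$ in every graph chart.

Let $\chi\in C_c^\infty(\mathcal O')$ be real. Let $a\in C_c^\infty(\mathbb R^{d-1};[0,1])$ equal $1$ on $\{|\eta|\le M\}$. Since $m=0$,

$$\operatorname{Lim}\|\operatorname{Op}'(a)\chi\mathsf DK\|_2=0.$$

By tameness, the traces $\chi J^{-1}\mathsf DKv$ have semiclassical $H^1$ norm at most $C|v|$. So

$$\|(1-\operatorname{Op}'(a))\chi J^{-1}\mathsf DK\|_2\le C/M.$$

Letting $M\to\infty$, we get $\operatorname{Lim}\langle\chi\mathsf DK,\chi J^{-1}\mathsf DK\rangle_2=0$.

Summed over a quadratic partition of unity on $\partial\Omega$, these inner products equal $(2\pi h)^{d-1}\dim Z_h$. This is a contradiction. ∎

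### 5.3 The Egorov theorem

**Proposition 8.** *Let $\rho\in\mathcal S(\mathbb R)$, and let $A$ be a uniformly bounded family of operators on $L^2(\Omega)$. Put*

$$\gamma=\rho(Q)AA^*\rho(Q)^*,\qquad\gamma_t=e^{-itQ}\gamma e^{itQ}.$$

*Then $\nu_\gamma=f_\gamma\mu$ with $f_\gamma\in L^1(\Sigma_\Omega)$, and $\nu_{\gamma_t}=(f_\gamma\circ\Phi_{-t})\mu$ for all $t$.*

*Proof. Step 1: absolute continuity for tame families.* Let $\gamma=KK^*$ with $K$ tame. In a chart, let $a_r(\xi)=a((\xi-\xi_0)/r)$, where $a\in C_c^\infty$ is real and $0<r\le1$. The kernel of $a_r(-ih\partial)$ is bounded by $C_N(r/h)^d\langle r(x-x')/h\rangle^{-N}$.

Lemma 1(b) with radius $h/r$ and the Cauchy–Schwarz inequality give, after a cutoff to the chart,

$$|a_r(-ih\partial)Kv(x)|^2\le C(r/h)^{d-1}|v|^2.$$

Consequently, for every real spatial cutoff $\chi$,

$$\nu_\gamma\big(\chi(x)^2a_r(\xi)^2\big)\le Cr^{d-1}\int\chi^2.$$

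This shows that $\nu_\gamma$ has no mass over the null set $\partial\Omega$. It also shows that balls of radius $r$ in phase space have measure $O(r^{2d-1})$. Over $\Omega$, ellipticity confines $\nu_\gamma$ to $\Sigma$. Hence $\nu_\gamma\le C\mu|_{\Sigma_\Omega}$.

*Step 2: bounded families in a window.* Let $\mathcal A_R$ be the space of uniformly bounded self-adjoint families acting in $\mathcal E_R$. Let $\gamma\in\mathcal A_R$ be nonnegative, and let $\pi_\varepsilon$ be the orthogonal projection onto the subspace of Lemma 7.

Then $\gamma^\varepsilon=\pi_\varepsilon\gamma\pi_\varepsilon$ has the form $KK^*$ with $K$ tame. The difference $\gamma-\gamma^\varepsilon$ has rank at most $2\varepsilon h^{1-d}$. So

$$\|\gamma-\gamma^\varepsilon\|_1+\|i[Q,\gamma-\gamma^\varepsilon]\|_1\le C\varepsilon.\tag{18}$$

By Step 1, $\nu_\gamma=f_\gamma\mu$ with $f_\gamma\in L^1(\Sigma_\Omega)$. By linearity this holds for every element of $\mathcal A_R$, including commutators $i[Q,\gamma]$.

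Apply Lemma 6 to $\gamma^\varepsilon$. The function $m$ is bounded, and $k^\kappa$ is integrable over $\{k^2>0\}$. So (13) is exactly the hypothesis of Lemma 2, and $\mathcal Lf_{\gamma^\varepsilon}=f_{i[Q,\gamma^\varepsilon]}$. Since $\mathcal L$ is closed, (18) gives

$$f_\gamma\in\operatorname{Dom}\mathcal L,\qquad\mathcal Lf_\gamma=f_{i[Q,\gamma]}.$$

This applies to each $\gamma_t$. As $Q$ is bounded on $\mathcal E_R$, the map $t\mapsto f_{\gamma_t}$ is continuously differentiable in $L^1$, with derivative $-f_{i[Q,\gamma_t]}=-\mathcal Lf_{\gamma_t}$. Hence $f_{\gamma_t}=f_\gamma\circ\Phi_{-t}$.

*Step 3.* By (12), the family in the statement is the $\|\cdot\|_1$ limit of its compressions to $\mathcal E_R$ as $R\to\infty$. Both conclusions pass to this limit. ∎

## 6. Proof of Theorem B

Assume that the periodic points of $\Phi_t$ form a null set. Fix a real $\chi\in C_c^\infty(\Omega)$. Define a positive measure $\alpha$ on $\mathbb R$ by

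$$\int G\,d\alpha=\operatorname{Lim}\operatorname{tr}_h(\chi^2G(Q)),\qquad G\in C_c(\mathbb R).$$

By (12), unit intervals have uniformly bounded $\alpha$-measure, and the formula extends to rapidly decreasing continuous $G$.

**Lemma 9.** *The measure $\alpha$ is a constant multiple of Lebesgue measure.*

*Proof.* Fix a compact neighbourhood $\mathcal C\subset\Omega$ of $\operatorname{supp}\chi$. Take $\varepsilon>0$ so small that the following hold for energies near $E$:

- trajectories from $\operatorname{supp}\chi$ stay in the interior of $\mathcal C$ for times in $[-\varepsilon,\varepsilon]$;
- trajectories from $\mathcal C$ stay in $\Omega$ for times in $[-2\varepsilon,2\varepsilon]$.

Let $\rho\in\mathcal S$ be real with $\operatorname{supp}\hat\rho\subset[-\varepsilon,\varepsilon]$. Fix $|t|>2\varepsilon$. We claim that

$$I:=\int e^{-it\omega}\rho(\omega)^2\,d\alpha(\omega)=0.$$

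For small $r>0$, choose finitely many real symbols $a_j$ with $\sum a_j^2\le\chi^2$ and equality near $\Sigma$. Choose them so that their supports meet $\Sigma$ and have diameter at most $r$. Let $A_j$ quantize $a_j$, with kernel compactly supported in $\Omega\times\Omega$. Put $K_j=\rho(Q)A_j$.

By ellipticity off $\Sigma$, $\|(\chi^2-\sum A_jA_j^*)\rho(Q)\|_2\to0$. Therefore

$$I=\sum_j\operatorname{Lim}\langle e^{-itQ}K_j,K_j\rangle_2.$$

Let $f_j$ and $f_*$ be the densities that Proposition 8 assigns to $K_jK_j^*$ and $\rho(Q)^2$. For small $h$ we have $\sum K_jK_j^*\le C\rho(Q)^2$. So $\sum f_j\le Cf_*$, with $C$ independent of $r$.

Choose symbols $0\le b_j\le1$ that equal $1$ near $\Psi_{[-\varepsilon,\varepsilon]}(\operatorname{supp}a_j)$ and are supported within distance $r$ of that set. The operator $\rho(Q)$ involves only times in $[-\varepsilon,\varepsilon]$, during which the boundary is not reached from $\operatorname{supp}a_j$. Egorov's theorem on $X$ and Duhamel's formula therefore give $\|K_j-\operatorname{Op}(b_j)K_j\|_2\to0$. In particular, $f_j$ vanishes outside $\operatorname{supp}b_j$.

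By the Cauchy–Schwarz inequality and Proposition 8,

$$|I|^2\le\Big(\sum_j\int f_j\,d\mu\Big)\Big(\sum_j\int(b_j^2\circ\Phi_t)f_j\,d\mu\Big).$$

If both $z$ and $\Phi_tz$ lie in $\operatorname{supp}b_j$, then $z$ belongs to

$$Z_r=\big\{z\in\Sigma|_{\mathcal C}:\operatorname{dist}\big(\Phi_tz,\Psi_{[-2\varepsilon,2\varepsilon]}z\big)\le Cr\big\}.$$

Hence $|I|^2\le C\int_{Z_r}f_*\,d\mu$.

As $r\downarrow0$, the sets $Z_r$ decrease to a set of points satisfying $\Phi_tz=\Phi_{t'}z$ for some $|t'|\le2\varepsilon<|t|$. These points are periodic, so they form a null set. Since $f_*\in L^1$, we get $I=0$.

Now take $\rho(\omega)=\rho_1(\varepsilon\omega)$ with $\rho_1(0)=1$, and let $\varepsilon\to0$. Then $\rho^2\alpha\to\alpha$ in $\mathcal S'$, so $\hat\alpha$ is supported at $0$. Thus $\alpha$ has a polynomial density. This density is constant, because unit intervals have bounded measure. ∎

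Apply Lemma 9 with $\chi=\theta_s$, for fixed $s$. Let $F$ be a smoothed step for which (S2) and Proposition 4(b) hold.

The function $1_{(-\infty,0]}-F$ is rapidly decreasing, and it is odd and continuous away from $0$. Its $\alpha$-integral is therefore zero. Since $\alpha$ has no atom at $0$,

$$\operatorname{Lim}\operatorname{tr}_h\theta_s^2(\Pi-F(Q))=0.$$

By Proposition 4(b) and (S2),

$$\operatorname{tr}\theta_s^2F(Q)=h^{-d}\int\theta_s^2W+O(h^{2-d}).$$

The sequence $h\to0$ was arbitrary. We conclude that

$$\mathcal R_h(\theta_s^2)\to0\quad\text{as }h\to0,\text{ for every fixed }s.\tag{19}$$

Finally, split

$$\mathcal R_h(1)=\mathcal R_h(\vartheta_M)+\sum_{Mh\le s<s_0}\mathcal R_h(\theta_s^2)+\sum_{s\ge s_0}\mathcal R_h(\theta_s^2).$$

Let first $h\to0$, and then $M\to\infty$ and $s_0\to0$. The last sum is finite and tends to zero by (19). The middle sum tends to zero by (11) and Lemma 3. By Lemma 5, the first term gives the boundary term of Theorem B. ∎

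## 7. Proof of Corollary C

**Part 1.** The inequality is invariant under dilations. We may therefore assume that $\Omega$ lies in a small ball of the flat unit torus and that $h=\lambda^{-1/2}$ is small. Take $V=0$, $E=1$, $c_0=\frac12$, and $T_0$ depending only on $d$.

On a convex domain, $\delta$ is concave along each chord. Following the longer side of the chord for half its length gives $\tau\ge\min(T_0,\ell/4)$.

Convexity also gives $|\{0<\delta<s\}|\le s|\partial\Omega|$. In particular $|\Omega|\le|\partial\Omega|$, since $\Omega$ is small. By (5),

$$\int_{\Sigma_\Omega}\tau^{-1}d\mu\le C(d)|\partial\Omega|.$$

The constants in (S1), (S2) and Proposition 4(a) now depend only on $d$. The proof of Theorem A thus gives $|\mathcal R_h(1)|\le C(d)|\partial\Omega|$.

**Part 2.** For $T\in\mathbb N$, let $Z_T(\Omega)$ be the set of points of $\Sigma_\Omega$ that have a period in $[1/T,T]$. We first show that $\Omega\mapsto\mu(Z_T(\Omega))$ is upper semicontinuous.

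Let $\Omega_j\to\Omega$. If points $y_j\in\partial\Omega_j$ converge to a point where $\partial\Omega$ is differentiable, then their outer normals converge to the normal there. By induction on the reflections, for almost every $z\in\Sigma_\Omega$ the $\Omega_j$-trajectories of $z$ converge to its $\Omega$-trajectory on $[0,T+1]$. The velocities converge away from the reflection times.

Suppose such a $z$ lies in infinitely many $Z_T(\Omega_j)$. At a limit of the periods, the $\Omega$-trajectory is back at its interior starting point, with the same velocity. So $z\in Z_T(\Omega)$. Fatou's lemma gives $\limsup\mu(Z_T(\Omega_j))\le\mu(Z_T(\Omega))$.

Next, $\mu(Z_T)=0$ for a polytope. Fix a finite sequence of faces, and let $G$ be the product of the corresponding reflections. By unfolding, a periodic trajectory with this sequence, starting at $x$ with velocity $v$, satisfies $dG\,v=v$ and $Gx=x+tv$ for some $t>0$. If $dG\ne I$, then $v$ lies in a proper subspace. If $dG=I$, then $v$ is parallel to the translation vector of $G$. In both cases the initial data form a null set, and there are countably many sequences.

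Polytopes are dense, so each set $\{\Omega:\mu(Z_T(\Omega))<1/j\}$ is open and dense. By Baire's theorem, their intersection over $T,j\in\mathbb N$ is a dense $G_\delta$. Theorem B applies to every body in it. ∎
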